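\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\renewcommand{\AA}{\mathbb A}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\w}{\mathbf w}
\newcommand{\f}{\mathbf f}\newcommand{\g}{\mathbf g}\renewcommand{\b}{\mathbf b}
\newcommand{\1}{\mathbf 1}\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\df}{def}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Prime values on complete intersections]{Prime values of polynomials on complete intersections and the circle method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
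We prove the Bateman--Horn formula, with a power saving, for any number of polynomials restricted to a complete intersection of low degree over $\FF_q[t]$. The polynomials need only be non-degenerate two at a time. The constant field is large but fixed. The number of variables is linear in the degree and does not depend on the number of polynomials. For linear forms this gives a Green--Tao--Ziegler theorem on every smooth complete intersection of low degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Linear forms in primes}
Let $d\geq 2$ and let $\FF_q$ have characteristic $p>d$. Let $X\subset\PP^{n-1}$ be a smooth complete intersection, defined by forms $\f=(f_1,\dots,f_R)$ of degree $d$ over $\FF_q$. Write $P_e$ for the space of polynomials in $t$ of degree at most $e$. The solutions $\x\in P_e^n$ of $\f(\x)=0$ describe rational curves on $X$. Lee \cite{Lee} counted them by the method of Birch \cite{Birch}. Browning, Vishe and Yamagishi \cite{BVY} did so with $n$ linear in $R$ and exponential in $d$. For $R=1$ and large $q$, Hase-Liu \cite{HL} needs only $n>2d(d-1)$, building on work of Pugin and Sawin \cite{SawinW}.

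We shall look for solutions at which prescribed polynomials are simultaneously prime. Problems of this kind over $\mathbb Z$ were promoted by Bourgain, Gamburd and Sarnak \cite{BGS}, and two types of result are relevant. Green, Tao and Ziegler \cite{GT,GTZ} treat any number of pairwise independent linear forms, with no non-linear equation present. Cook and Magyar \cite{CM} and Yamagishi \cite{Yam} treat non-linear equations, with $n$ at least exponential in $d$, and the primes are the $n$ coordinates. Our first result allows non-linear equations and arbitrarily many primes at the same time.

\begin{theorem}\label{t:linear}
Let $n\geq 20d(R+2)$ and $k\geq1$. There exist $q_0$ and $\delta>0$, depending only on $d,n,k$, such that the following holds when $q\geq q_0$ and $p>d$. Let $X$ be as above, and let $L_1,\dots,L_k$ be non-zero, pairwise non-proportional linear forms over $\FF_q$. Then the number of $\x\in P_e^n$ such that $\f(\x)=0$ and $L_1(\x),\dots,L_k(\x)$ are all irreducible of degree $e$ is
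$$
\frac{q^{n(e+1)-R(de+1)}}{e^k}\left(\mathfrak S+O(q^{-\delta e})\right)\qquad(e\to\infty),
$$
where $\mathfrak S>0$ is the product of local densities. As $e$ varies, these points are Zariski dense in $X_{\FF_q(t)}$.
\end{theorem}

In particular, $X$ contains long progressions of prime points.

\begin{corollary}\label{c:lines}
Let $n\geq 50d^2R$ and $m\geq2$, let $q$ be large in terms of $d,n,m$, and let $c_1,\dots,c_m\in\FF_q$ be distinct. For every large $e$ there exist $\x,\y\in P_e^n$, spanning a line in $X$, such that the $mn$ coordinates of $\x+c_1\y,\dots,\x+c_m\y$ are pairwise non-proportional irreducible polynomials of degree $e$.
\end{corollary}

\subsection*{The Bateman--Horn formula}
The main theorem allows polynomials of higher degree, lower order terms and congruence conditions. The \emph{rank} of a system of forms over $\FF_q$ is the least codimension of $\{\nabla g=0\}$ in $\AA^n$, where $g$ runs over the non-trivial $\overline\FF_q$-linear combinations of members of equal degree. The empty set has infinite codimension, so linear members are only required to be independent.

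Call $F\in\FF_q[t][x_1,\dots,x_n]$ \emph{$e$-admissible} if the coefficient of each monomial of degree $\deg F-a$ lies in $P_{ae}$. Then the leading form $F^\circ$ is defined over $\FF_q$, and $F$ maps $P_e^n$ to $P_{e\deg F}$.

Let $f_1,\dots,f_R,F_1,\dots,F_k$ be $e$-admissible. Fix a monic $M\in\FF_q[t]$ and a vector $\b\in\FF_q[t]^n$. For a place $v$, with uniformiser $\varpi$ and residue field of size $q_v$, put
$$
\sigma_v=\lim_{a\to\infty}q_v^{aR}\operatorname{meas}\left\{\x\in\Omega_v:\ \f(\x)\equiv0\bmod\varpi^a,\ F_1(\x),\dots,F_k(\x)\in\cO_v^*\right\}.
$$
Here $\Omega_v=\b+M\cO_v^n$ for finite $v$. At $v=\infty$ we take $\Omega_v=\cO_v^n$ and replace each polynomial $F(\x)$ by $t^{-e\deg F}F(t^e\x)$. The singular series is
$$
\mathfrak S=\sigma_\infty\prod_{v\neq\infty}(1-q_v^{-1})^{-k}\sigma_v .
$$

\begin{theorem}\label{t:main}
Let $d\geq2$ and $n,R,k\geq1$. There exist $q_0$ and $\delta>0$, depending only on $d,n,k$, such that the following holds when $q\geq q_0$ and $p>d$. Let $f_1,\dots,f_R$ be $e$-admissible of degree $d$, and let $F_1,\dots,F_k$ be $e$-admissible of degrees $d_1,\dots,d_k\in[1,d]$. Assume that every system consisting of $\f^\circ$ and at most two of $F_1^\circ,\dots,F_k^\circ$ has rank at least $18d(R+2)$. Then the number of $\x\in P_e^n$ such that $\f(\x)=0$, $\x\equiv\b\bmod M$, and each $F_i(\x)$ is irreducible of degree $d_ie$, is
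$$
\frac{q^{n(e+1)-R(de+1)}}{d_1\cdots d_k\,e^k}\left(\mathfrak S+O(q^{-\delta e})\right).
$$
The implied constant depends only on $d,n,k,q,M$. The product $\mathfrak S$ converges absolutely, and its factors with $v\nmid M$ have product at least $1/2$.
\end{theorem}

Here $q$ is fixed and $e\to\infty$, as in the twin prime theorem of Sawin and Shusterman \cite{SS}. The opposite limit is treated by Entin \cite{Entin}. There are two limitations: $q$ must be large in terms of $k$, and polynomials with proportional leading forms, such as twin primes, are excluded.

\subsection*{The method}
We remove the primality conditions one at a time. To remove the condition on $F_l$, we apply the circle method to the single equation $F_l(\x)=u$, with $u$ prime. The equations $\f=0$ and the other primality conditions are not expanded in characters. They are built into a very singular variety, on which the whole minor arc contribution is one exponential sum. That sum is controlled by the dimension of a critical locus. A critical frequency forces $F_l^\circ(\x)$ to have many repeated roots, which exactly pays for the choice of frequency. If the frequency is minor, then $\x$ must also degenerate in a second way, and this gives the saving. Hence only pairs of polynomials enter the hypothesis.

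Several ingredients come from earlier work. Encoding primes by ordered roots follows Hast and Matei \cite{HM} and Sawin \cite{SawinS}. Proposition~\ref{p:dim} combines a weighted degeneration like that of Hase-Liu \cite{HL} with breaking curves into low degree pieces, as in \cite{HRS}, and with tangent vectors of smaller degree, as in \cite{BS}. Proposition~\ref{p:vanish} is a variant, with parameters, of the estimates of Deligne and Katz \cite{KatzS}. The Newton step in Lemma~\ref{l:spray} is modelled on Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dr}.

\section{Background on finite fields and function fields}

The letter $C$ denotes constants depending only on $d,n,k$. The same holds for terms $O(1)$ in dimensions and exponents. Geometric statements are made over $\overline\FF_q$, and $\psi$ is a non-trivial additive character of $\FF_q$.

\subsection{Points on varieties over finite fields}
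If $V\subset\AA^N$ is cut out by equations of degree at most $d$, then B\'ezout's theorem and \cite[Lemma 2.1]{BVY} give
\begin{equation}\label{e:count}
\#V(\FF_q)\leq d^Nq^{\dim V}.
\end{equation}
In a family of closed cones, with positive weights, dimension is upper semicontinuous. Hence replacing equations by their leading forms cannot lower the dimension. Likewise, no fibre of a homogeneous map on a cone has larger dimension than the fibre over $0$.

Say that a sequence $(a_\nu)_{\nu\geq1}$ has \emph{complexity} at most $B$ if $a_\nu=\sum_{i\leq B}\pm\lambda_i^\nu$ for some $\lambda_i\in\mathbb C$. If also $a_\nu=O(T^\nu)$, with any implied constant, then every uncancelled $\lambda_i$ satisfies $|\lambda_i|\leq T$. Thus
\begin{equation}\label{e:complexity}
|a_1|\leq BT.
\end{equation}

\begin{lemma}\label{l:betti}
Let $V\subset\AA^N$ be cut out over $\FF_q$ by at most $N$ equations of degree at most $d$. Let $a_1,\dots,a_l$ be monic polynomials in $t$ whose lower coefficients are disjoint sets of coordinates of $\AA^N$. Then
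$\sum_{V(\FF_{q^\nu})}\mu(a_1)\cdots\mu(a_l)$
has complexity at most $C^N$, where $\mu$ is the M\"obius function of $\FF_{q^\nu}[t]$.
\end{lemma}

\begin{proof}
We use two results. By \cite[Thm.~12]{KatzB}, on a subscheme of $\AA^m$ cut out by $r$ equations of degree at most $d$, the compactly supported Betti numbers of $\cL_\psi(P)$ have sum at most $C^{m+r}$ when $\deg P\leq d+1$. By \cite[Cor.~3.4.1]{KatzA}, for a lisse sheaf on a smooth affine variety $U$, restriction to a general hyperplane section is injective on $H^i$ for $i<\dim U$.

A monic $a$ is square-free if and only if $ab+a'c=1$ is soluble with $\deg b,\deg c<\deg a$, and the solution is then unique. Since $p$ is odd, $\mu(a)=(-1)^{\deg a}\chi(\operatorname{disc}a)$, where $\chi$ is the quadratic character. Detect the equations of $V$ with additive characters. Up to a sign and a power of $q^\nu$, our sum becomes the sum of the traces of a lisse sheaf $\mathcal F=\cL_\psi(P)\otimes\cL_\chi$ on a smooth variety $U\subset\AA^{4N}$. Here $\deg P\leq d+1$, and $U$ is cut out by $O(N)$ equations of degree at most $2$.

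Take $2$-adic coefficients. Then $\cL_\chi$ is trivial modulo the maximal ideal. So $\mathcal F$ and $\cL_\psi(P)$ have the same Euler characteristic on each linear section of $U$, and it is at most $C^N$ in absolute value. Let $b(U)$ be the sum of the Betti numbers of $\mathcal F^\vee$. Since $H^i$ vanishes for $i>\dim U$, we have $b(U)\leq C^N+2b(U\cap H)$ for a general hyperplane $H$. Iterating, and then applying Poincar\'e duality and the trace formula, proves the lemma.
\end{proof}

\subsection{Characters}
We identify $P_m$ with $H^0(\PP^1,\cO(m))$. A linear functional $\alpha$ on $P_m^S$ \emph{factors through} an effective divisor $Z$ if it kills every tuple vanishing on $Z$. Let $\deg\alpha$ be the least degree of such a divisor. The set $\{\deg\alpha\leq J\}$ is closed, because divisors of degree $J$ form a projective space.

Assume that $1\leq J\leq m/2$. If $\alpha$ factors through two divisors of degree at most $J$, then it factors through their greatest common divisor. So each $\alpha$ with $\deg\alpha\leq J$ has a unique minimal divisor, its \emph{conductor}. Let $c_Z(u)=\sum\psi(\alpha(u))$, the sum being over $\alpha$ of conductor $Z$. This Ramanujan sum is multiplicative in $Z$, and
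\begin{equation}\label{e:major}
\sum_{\deg\alpha\leq J}\psi(\alpha(u))=\sum_{\deg Z\leq J}c_Z(u)=T_J(u)-qT_{J-1}(u),
\end{equation}
where $T_j(u)=q^{Sj}\#\{Z:\deg Z=j,\ Z\mid u\}$. Indeed, $T_j$ counts a functional of degree $i\leq j$ exactly $\#\PP^{j-i}(\FF_q)$ times.

\subsection{An auxiliary estimate}
Let $\g=(g_1,\dots,g_S)$ be forms over $\FF_q$ of degrees $m_1,\dots,m_S\in[1,d]$, and put $\Delta=\sum m_i$. For $\x\in P_e^n$, the Jacobian matrix defines linear maps
$$
J_m(\x):P_m^n\to\bigoplus_iP_{(m_i-1)e+m},\qquad \y\mapsto\nabla\g(\x)\y .
$$
Put $e_0=\lceil e/2\rceil$, and let $\kappa(\x)=\kappa_\g(\x)$ be the dimension of the cokernel of $J_{e_0}(\x)$.

\begin{lemma}\label{l:coker}
If $e_0\leq m\leq e$, then the cokernel of $J_m(\x)$ has dimension at most $2\kappa(\x)$. If $\kappa(\x)\leq e_0$, then the maximal minors of $\nabla\g(\x)$ are not all zero, and their greatest common divisor $H$ on $\PP^1$ has degree at most $\kappa(\x)$. In that case, for $m\geq e_0+\kappa(\x)$, the image of $J_m(\x)$ contains every tuple vanishing on $H$.
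\end{lemma}

\begin{proof}
If $B$ is the target of $J_{e_0}$, then the target of $J_m$ is $B+t^{m-e_0}B$. This gives the first claim.

View $\nabla\g(\x)$ as a map $\cO^n\to\bigoplus\cO((m_i-1)e)$. If its cokernel has positive rank, then some summand injects into the cokernel, and so $\kappa(\x)>e_0$. Otherwise the cokernel has length $\deg H$ and is killed by the ideal of $H$. Let $\mathcal K$ be the kernel. The image sheaf is globally generated, so for $m\geq0$ the cokernel of $J_m$ has dimension $\deg H+h^1(\mathcal K(m))$. Since $\mathcal K$ is a sum of line bundles and $h^1(\mathcal K(e_0))\leq\kappa(\x)$, we have $h^1(\mathcal K(m))=0$ for $m\geq e_0+\kappa(\x)$. Then $J_m$ maps onto the sections of the twisted image sheaf.
\end{proof}

Call $\xi\in P_2^n$ \emph{good} if $\nabla\g(\xi):\overline\FF_q^{\,n}\to\bigoplus P_{2m_i-2}$ is surjective, and \emph{bad} otherwise.

\begin{lemma}\label{l:bad}
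Suppose that $\g$ has rank at least $c$.
\begin{enumerate}
\item Suppose that all $m_i$ equal $m\geq2$, and let $\beta\neq0$ be a functional on $P_{m-1}^S$. Then $\{\xi\in P_1^n:\beta\circ\nabla\g(\xi)=0\}$ has codimension at least $c$.
\item The bad $\xi$ have codimension at least $c-2\Delta$ in $P_2^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The classes $[\beta]$ for which the dimension is largest form a closed subset of projective space, stable under $\mathrm{GL}_2$. By Borel's fixed point theorem, we may assume that $\beta$ is invariant under all translations of $t$. As $m<p$, this forces $\beta$ to depend only on the coefficients of $t^{m-1}$. The condition on $\xi=\xi_0+\xi_1t$ is then $\nabla g(\xi_1)=0$, for a non-trivial combination $g$ of the $g_i$.

(2) Fix a functional $\beta\neq0$ on $\bigoplus P_{2m_i-2}$, a space of dimension at most $2\Delta$. It is enough to show that $\beta\circ\nabla\g(\xi)=0$ has codimension at least $c$. Let $m$ be the largest $m_i$ for which the component of $\beta$ is non-zero. If $m=1$ there are no solutions. Otherwise we pass to leading forms, and so assume that all $m_i$ equal $m$. Since $P_{2m-2}=P_{m-1}+t^{m-1}P_{m-1}$, part (1) shows that the solution cone meets $P_1^n$ or $tP_1^n$ in codimension at least $c$. Hence it has codimension at least $c$ in $P_2^n$.
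\end{proof}

\begin{prop}\label{p:dim}
If $\g$ has rank at least $18\Delta$, then for every $s\geq0$,
$$
\dim\{\x\in P_e^n:\g(\x)=0,\ \kappa(\x)\geq s\}\leq(n-\Delta)e-3s+O(1).
$$
\end{prop}

\begin{proof}
If $e$ is odd, then regarding $\x$ as an element of $P_{e+1}^n$ does not decrease $\kappa$. So assume that $e=2L$. Put $\omega(2l)=2l^2$ and $\omega(2l+1)=l^2+(l+1)^2$, and substitute
$$
\x=\sum_{a=0}^{2L}\ve^{\omega(a)}\x_at^a,\qquad \y=\sum_{a=0}^{L}\ve^{a^2}\y_at^a .
$$
For $0\leq l<L$, let $\xi_l=\x_{2l}+\x_{2l+1}u+\x_{2l+2}u^2$. Setting $t=\ve^{-2l-1}u$, we find that the terms of lowest order in $\ve$ of $\x$ and $\y$ are $u^{2l}\xi_l$ and $u^l(\y_l+\y_{l+1}u)$. Divide each coefficient of $\g(\x)$ and of $\nabla\g(\x)\y$ by the corresponding power of $\ve$, and let $\ve\to0$. The equations become $\g(\xi_l)=0$ for all $l$. Apart from $S$ rows, the rows of $J_L(\x)$ become the coefficients of $u,\dots,u^{2m_i-1}$ in
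$$
\nabla g_i(\xi_l)(\y_l+\y_{l+1}u)\qquad(1\leq i\leq S,\ 0\leq l<L).
$$
If $\xi_l$ is good, its rows are independent as linear forms in $\y_{l+1}$, which does not occur in the earlier rows. So if $b$ of the $\xi_l$ are bad, the limiting cokernel has dimension at most $S+2\Delta b$.

Let $N(L,b)$ be the dimension of the set of $(\x_0,\dots,\x_{2L})$ with all $\g(\xi_l)=0$ and exactly $b$ bad $\xi_l$. By semicontinuity, it suffices to show that
$$
N(L,b)\leq2L(n-\Delta)-6\Delta b+O(1).
$$
We choose the constant to cover $L\leq1$ and use induction. If $\xi_{L-1}$ is good, then the $2\Delta$ non-constant coefficients of $\g(\xi_{L-1})$ have independent differentials in $(\x_{2L-1},\x_{2L})$. This part therefore has dimension at most $N(L-1,b)+2(n-\Delta)$. If $\xi_{L-1}$ is bad, then by Lemma~\ref{l:bad} the last four vectors lie in a set of dimension at most $4n-16\Delta$. This part has dimension at most
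$$
\max_{b'\geq b-2}N(L-2,b')+4(n-\Delta)-12\Delta .
$$
Both bounds are satisfactory.
\end{proof}

\subsection{A vanishing theorem}
Let $\widehat Y$ be a closed subscheme of an affine space which is a cone for positive weights prime to $p$. It may be arbitrarily singular. Let $z$ be a coordinate of weight $1$, and put $Y=\{z=1\}$ and $Y_\infty=\{z=0\}$. Let $U\subset\AA^r$ be open, and let $G$ be a function on $\widehat Y\times U$ which is homogeneous of weight $w\geq1$ on $\widehat Y$.

Call a point of $Y_\infty\times U$ \emph{regular} if it is in the image of a smooth morphism $T\to\widehat Y\times U$ with the following property. There is a morphism $a:T\to W$, through which $z$ factors, such that $(a,G):T\to W\times\AA^1$ is smooth. Let $\Sigma$ be the set of points of $Y_\infty\times U$ that are not regular.

\begin{prop}\label{p:vanish}
Suppose that $\dim Y\leq N$ and $\max(r,\dim\Sigma)\leq\sigma$. Then
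$$
H^i_c(Y\times U,\cL_\psi(G))=0\quad\text{for } i>N+r+\sigma .
$$
\end{prop}

\begin{proof}
Let $\overline Y$ be the weighted projectivisation of $\widehat Y$, and let $j:Y\times U\to\overline Y\times U$ be the inclusion. Put $\mathcal F=\cL_\psi(G)[N+r]$, which lies in ${}^pD^{\leq0}$. Let $\mathcal C$ be the restriction of $Rj_*\mathcal F$ to the boundary.

We claim that $\mathcal C$ vanishes at the image of each regular point. Let $W$ be any scheme of finite type with a function $z$. Up to a shift, the sheaf $\cL_\psi(u/z^w)$ on $W[1/z]\times\AA^1_u$ is the relative Fourier transform of the constant sheaf on $\{vz^w=1\}$. That set is closed in $W\times\AA^1_v$. The Fourier transforms defined with and without compact supports agree \cite[Th\'eor\`eme 1.3.1.1]{Laumon}, so they commute with both $j_!$ and $Rj_*$. Hence the derived direct image of $\cL_\psi(u/z^w)$ vanishes along $z=0$. By smooth base change, the same holds for $\cL_\psi(G/z^w)$ on $\widehat Y\times U$ at regular points.

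To descend to $\overline Y$, let $S\subset\widehat Y$ be the slice where some coordinate equals $1$. Then $S\times\mathbb G_m\to\widehat Y$ is \'etale, so the vanishing holds on $S\times U$. The corresponding chart of $\overline Y$ is the quotient of $S$ by a finite group, and taking invariants proves the claim.

By Artin's theorem \cite[Th\'eor\`eme 4.1.1]{BBD}, direct image under an affine morphism preserves ${}^pD^{\leq0}$. Also, a complex in ${}^pD^{\leq0}$ with support of dimension at most $m$ has $H^i_c=0$ for $i>m$. Applied to $j$, these facts give $H^i_c(\mathcal C)=0$ for $i>\sigma-1$. Applied to the projection $\mathrm{pr}:Y\times U\to U$, they give
$$
H^i_c(\overline Y\times U,Rj_*\mathcal F)=H^i_c(U,R\mathrm{pr}_*\mathcal F)=0\quad\text{for }i>r .
$$
The triangle $j_!\mathcal F\to Rj_*\mathcal F\to\mathcal C$ now shows that $H^i_c(\mathcal F)=0$ for $i>\sigma$.
\end{proof}

\section{The singular series}

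From now on we assume the hypotheses of Theorem~\ref{t:main} and put $c=18d(R+2)$. Note that $n\geq c$. Define
$$
\ve_v(u)=\frac{1-q_v\1_{v\mid u}}{q_v-1},\qquad\text{so that}\quad 1+\ve_v(u)=\frac{\1_{v\nmid u}}{1-q_v^{-1}} .
$$
For $a\geq0$ and $I\subset\{1,\dots,k\}$, let
$$
A_v(a,I)=\int_{\Omega_v}c_{av}(\f(\x))\prod_{i\in I}\ve_v(F_i(\x))\,d\x .
$$

\begin{lemma}\label{l:local}
Suppose that $(a,I)\neq(0,\emptyset)$, and that $a\geq2\operatorname{ord}_vM$ if $v\mid M$. Then
$|A_v(a,I)|\leq C^{a+1}q_v^{-2\max(a,1)}$.
\end{lemma}

\begin{proof}
Write $Q=q_v$, and suppose first that $a\leq1$. We use Katz's theorem \cite{KatzS}, in the form stated in \cite{HL}. If a polynomial on $\FF_Q^n$ has degree between $2$ and $d$, and the gradient of its leading form vanishes in codimension at least $c$, then its exponential sum is at most $CQ^{n-c/2}$ in absolute value. So this bound holds for every non-trivial combination of $\f,F_i,F_j$ modulo $v$, the sum being zero in the linear case.

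For $\#I\leq1$ it follows that $|A_v(a,I)|\leq CQ^{R+1-c/2}$. It also follows that any $S$ members of $(\f,F_i,F_j)$ vanish modulo $v$ with probability at most $CQ^{-S}$. This settles the case $\#I\geq2$, because
$$
|c_{av}(\f)|\leq1+Q^R\1_{v\mid\f},\qquad|\ve_v(u)|\leq\min(1,\1_{v\mid u}+2/Q).
$$

Now let $a\geq2$ and $b=\lfloor a/2\rfloor$. Averaging over translations by $\varpi^{a-b}\cO_v^n$ gives
$$
|A_v(a,I)|\leq Q^{aR}\max_{\lambda}\operatorname{meas}\{\x\in\cO_v^n:\nabla(\lambda.\f)(\x)\equiv0\bmod\varpi^b\},
$$
where $\lambda\in\cO_v^R$ is primitive. Expand $\x=\sum\x_i\varpi^i$, and give $\x_i$ a positive weight that is strictly increasing and strictly concave in $i$. For $(d-1)i<b$, the terms of top weight in the coefficient of $\varpi^{(d-1)i}$ are $\nabla(\bar\lambda.\f^\circ)(\x_i)$. So the solutions have codimension at least $cb/(d-1)\geq ca/(3d)$. By \eqref{e:count}, we obtain $|A_v(a,I)|\leq d^{na}Q^{aR-6a(R+2)}$.
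\end{proof}

Let $Z_0,\dots,Z_k$ be effective divisors on $\PP^1$, with $Z_1,\dots,Z_k$ square-free. Put
$$
A(Z_0,\dots,Z_k)=\prod_vA_v(\operatorname{ord}_vZ_0,\{i\geq1:v\mid Z_i\}).
$$

\begin{lemma}\label{l:series}
Let $q$ be large. Then $\mathfrak S$ has the properties stated in Theorem~\ref{t:main}. If $J_0,\dots,J_k\geq J$, then
$$
(1-q^{-1})^k\sum_{\deg Z_i\leq J_i}A(Z_0,\dots,Z_k)=\mathfrak S+O(q^{-J/2}).
$$
\end{lemma}

\begin{proof}
We have $\sum_{a\leq a_0}c_{av}(\f)=q_v^{a_0R}\1_{a_0v\mid\f}$. Therefore $\sum_{a,I}A_v(a,I)=(1-q_v^{-1})^{-k}\sigma_v$. For $v\nmid M$ this differs from $1$ by at most $Cq_v^{-2}$, which gives the first claim. Lemma~\ref{l:local} also gives
$$
\sum|A(Z_0,\dots,Z_k)|\,q^{\frac12\deg\operatorname{lcm}(Z_0,\dots,Z_k)}\ll\prod_v(1+Cq_v^{-3/2})\ll1,
$$
and this bounds the tail.
\end{proof}

\section{Application of the circle method}

Put $E=n(e+1)-R(de+1)$. Proposition~\ref{p:dim} applies to $\f^\circ$ together with any two of the $F_i^\circ$. Combined with \eqref{e:count}, it gives
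\begin{equation}\label{e:upper}
\#\{\f(\x)=0\}\leq C^eq^{E+O(1)},\qquad
\#\{\f(\x)=0,\ F_i(\x)=u\}\leq C^eq^{E-d_ie+O(1)},
\end{equation}
uniformly in $u$, where $\x$ runs over $P_e^n$.

\subsection{A major arc approximation}
Let $\widetilde P_m\subset P_1^{\otimes m}$ be the cone of pure tensors, and let $\pi:\widetilde P_m\to P_m$ be the multiplication map. This map is finite. Its fibre over $u\neq0$ is the set of orderings of the zeros of $u$ on $\PP^1$. Let $\tau$ be the cyclic shift of the factors, and let $\Lambda^*(u)$ be the number of points of $\pi^{-1}(u)$ fixed by $\tau\circ\mathrm{Fr}_q$. Then
\begin{equation}\label{e:Lambda}
\Lambda^*(u)=\1_{\deg u=m}\Lambda(u)+\1_{u\in\FF_q},\qquad
\Lambda(u)=-\sum_{a\mid u}\mu(a)\deg a,
\end{equation}
where $\Lambda$ is the von Mangoldt function and $a$ is monic.

Define the \emph{defect} $\df(u)$ to be $m$ minus the number of distinct zeros of $u$ on $\PP^1$, and put $\df(0)=m+1$. We need three facts about it.
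\begin{itemize}
\item The elements of defect $j$ have codimension at least $j$ in $P_m$.
\item The multiple zeros of $u\neq0$ have total multiplicity at most $2\df(u)$.
\item Above $u\neq0$, the cone $\widetilde P_m$ is smooth and the image of $d\pi$ has codimension $\df(u)$. Indeed, this image consists of the multiples of $u/\operatorname{rad}(u)$.
\end{itemize}

For $1\leq J\leq m/20$, put
\begin{align*}
\Lambda^{\mathrm{maj}}_J(u)&=q^{-m-1}\sum_{\deg\beta\leq J}\ \sum_{u'\in P_m}\Lambda^*(u')\psi(\beta(u-u')),\\
\Lambda^\sharp_J(u)&=(1-q^{-1})\sum_{\substack{\deg Z\leq J\\ Z\text{ square-free}}}\ \prod_{v\mid Z}\ve_v(u).
\end{align*}
The function $\Lambda^\sharp_J$ is a linear combination of the functions $\1_{D\mid u}$ with $\deg D\leq J$. The absolute values of the coefficients have sum $O(q^{2J})$.

\begin{lemma}\label{l:weil}
We have $\Lambda^{\mathrm{maj}}_J(u)=\Lambda^\sharp_J(u)+O(Jq^{3J-m/2})$.
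\end{lemma}

\begin{proof}
Let $\beta$ have conductor $Z$, and trivialise $\cO(m)$ along $Z$. The $u'$ that are not coprime to $Z$ contribute $O(qJ)$ to the inner sum. For the others, expand $\psi(-\beta(u'))$ in characters of $H^0(\cO_Z)^*$. Characters that are non-trivial on $\FF_q^*$ contribute nothing. The remaining non-trivial characters are ray class characters, whose prime sums are $O(Jq^{m/2+1})$ by Weil's Riemann hypothesis. Hence
$$
q^{-m-1}\sum_{u'}\Lambda^*(u')\psi(-\beta(u'))=(1-q^{-1})\frac{\mu(Z)}{\varphi(Z)}+O(Jq^{J-m/2}).
$$
There are $O(q^{2J})$ choices of $\beta$, and $\mu(Z)c_Z(u)/\varphi(Z)=\prod_{v\mid Z}\ve_v(u)$ for square-free $Z$.
\end{proof}

\subsection{Removing one prime}

\begin{prop}\label{p:peel}
Let $1\leq l\leq k$ and $1\leq J\leq e/20$. Let $D_{l+1},\dots,D_k$ be effective divisors with $\deg M+\sum\deg D_i\leq J/4$. Put
$$
w(\x)=\1_{\f(\x)=0}\,\1_{\x\equiv\b\bmod M}\prod_{i<l}\Lambda^*(F_i(\x))\prod_{i>l}\1_{D_i\mid F_i(\x)} .
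$$
Then
$$
\Big|\sum_{\x\in P_e^n}w(\x)\,(\Lambda^*-\Lambda^\sharp_J)(F_l(\x))\Big|\leq C^eq^{E-J/(16k)+O(1)} .
$$
\end{prop}

We first set up the geometry. For a scalar variable $z$, write $\widetilde F(z,\x)=z^{\deg F}F(\x/z)$. Let $Y'$ be the scheme of tuples $(z,\x,u_1,\dots,u_{l-1})$, with $\x\in P_e^n$ and $u_i\in\widetilde P_{d_ie}$, such that
$$
\widetilde\f(z,\x)=0,\qquad\x\equiv z\b\bmod M,
$$
$$
\pi(u_i)=\widetilde F_i(z,\x)\ \ (i<l),\qquad D_i\mid\widetilde F_i(z,\x)\ \ (i>l).
$$
Let $\widehat Y=Y'\times\widetilde P_{d_le}$, with last coordinate $u_l$. This is a cone in which $z$ and $\x$ have weight $1$ and $u_i$ has weight $d_i$. Let $U$ be the open set of functionals $\beta$ on $P_{d_le}$ with $\deg\beta>J$, so that $r=d_le+1$. Put
$$
G=\beta\big(\widetilde F_l(z,\x)-\pi(u_l)\big).
$$
In this subsection $\kappa$ refers to the system $(\f^\circ,F_l^\circ)$.

\begin{lemma}\label{l:spray}
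A point of $Y_\infty\times U$ is regular if its coordinate $\x=\x_0$ satisfies
\begin{equation}\label{e:tame}
\kappa(\x_0)\leq J/8\qquad\text{and}\qquad\df(F_i^\circ(\x_0))\leq J/(8k)\ \text{ for all }i<l .
\end{equation}
\end{lemma}

\begin{proof}
We construct a family of local motions of $Y'$ which fix $z$ and move $G$.

The corank for $\f^\circ$ alone is at most $\kappa(\x_0)$. By Lemma~\ref{l:coker}, the maximal minors of $\nabla\f^\circ(\x_0)$ have a greatest common divisor $H$ of degree $s\leq J/8$. Let $\mathsf J=\nabla_\x\widetilde\f(z,\x)$. Take a linear combination $\Theta$ of its maximal minors, with general constant coefficients. At $(0,\x_0)$, the divisor of $\Theta$ is the sum of $H$ and a divisor disjoint from $H$. Choose the coordinate $t$ on $\PP^1$ so that $\infty$ avoids this divisor, the zeros of $M$, the $D_i$, and the zeros of $F_i^\circ(\x_0)$ for $i<l$.

We work over an affine \'etale neighbourhood $W=\operatorname{Spec}A$ of our point of $Y'$, which we shrink as necessary. For $i<l$, the coordinate $u_i$ gives a factorisation
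$$
\widetilde F_i(z,\x)=\gamma_i\prod_a(t-\theta_{ia}),\qquad\gamma_i\in A^*,\ \theta_{ia}\in A .
$$
Let $\rho_i$ be the product of those factors that give multiple zeros at our point. Let $\rho\in A[t]$ be the product of the $\rho_i$ and of the monic equations of $M$ and the $D_i$. By \eqref{e:tame}, we have $\deg\rho\leq J/2$.

By Hensel's lemma, $\Theta=h\Theta'$, where $h\in A[t]$ is monic of degree $s$ and defines $H$ at our point, and $\Theta'$ is invertible modulo $h^2$. Cramer's rule gives a matrix $\mathsf T_0$ with $\mathsf J\mathsf T_0=\Theta I$. Multiply it by the inverse of $\Theta'$ and reduce modulo $h^2$. We obtain an $n\times R$ matrix $\mathsf T$ over $A[t]$, with entries of degree less than $2s$, such that
$$
\mathsf J\mathsf T=h\mathsf E,\qquad\mathsf E\equiv I\bmod h .
$$
Put $e'=e-\deg\rho-2s$, and note that $e'\geq e_0+\kappa(\x_0)$. For variables $\y\in P_{e'}^n$ and $\w\in P_{s-1}^R$, let
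$$
\x'=\x+\rho h(h\y+\mathsf T\w).
$$
This has degree at most $e$. Taylor's formula gives
$$
\widetilde\f(z,\x')=\rho h^2\,\Phi(\y,\w),\qquad\Phi=\mathsf J\y+\mathsf E\w+(\text{higher order terms in }\y,\w),
$$
where $\Phi$ takes values in $P_{(d-1)e+e'}^R$. At our point the linear part of $\Phi$ is surjective. Indeed, $\mathsf J\y$ gives all multiples of $h$ by Lemma~\ref{l:coker}, and $\mathsf E\w$ gives all residues modulo $h$. So $\{\Phi=0\}$ is smooth over $W$ at our point of the zero section $\y=\w=0$.

Since $\x'\equiv\x\bmod\rho$, the vector $\x'$ satisfies the conditions at $M$ and the $D_i$, and $\rho_i$ divides $\widetilde F_i(z,\x')$. The quotient has simple zeros at our point, so the remaining $\theta_{ia}$ extend to zeros of it on an \'etale neighbourhood $T$ in $\{\Phi=0\}$. We thus have a smooth projection $a:T\to W$ and a morphism $b:T\to Y'$, given by $(z,\x')$ and these zeros. After shrinking, the zero section lifts to $T$, and $b$ restricts on it to the \'etale map $W\to Y'$.

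The morphism $b$ is smooth at our point. To see this, choose functions $\mathbf s=(s_1,\dots,s_m)$ cutting out the section, so that $(a,\mathbf s):T\to W\times\AA^m$ is \'etale. Then $(b,\mathbf s):T\to Y'\times\AA^m$ is a morphism of flat $\AA^m$-schemes which is \'etale on the fibre over $0$. It is therefore \'etale at our point.

Multiply $T$ and $W$ by $\widetilde P_{d_le}\times U$. As $z$ factors through $a$, it remains to show that $G\circ b$ has non-zero differential along the fibre of $a$. Apply Lemma~\ref{l:coker} to $(\f^\circ,F_l^\circ)$, obtaining a divisor $H'$ of degree at most $J/8$. For every $u\in P_{(d_l-1)e+e'}$ vanishing on $H'$, there is a $\y$ with
$$
\nabla\f^\circ(\x_0)\y=0,\qquad\nabla F_l^\circ(\x_0)\y=u .
$$
The vector $(\y,0)$ is tangent to the fibre of $a$, and the derivative of $G\circ b$ along it is $\beta(\rho h^2u)$. If this vanished for all such $u$, we would have $\deg\beta\leq\deg\rho+2s+\deg H'\leq J$. This contradicts $\beta\in U$.
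\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:peel}]
We begin by showing that
\begin{equation}\label{e:Sigma}
\dim\Sigma\leq E-J/(8k)+O(1).
\end{equation}
Consider a point of $\Sigma$. We must have $\pi(u_l)=F_l^\circ(\x)$, for otherwise $G$ has non-zero differential in $\beta$. So $\x$ determines $u_1,\dots,u_l$ up to finitely many choices. Let $j=\df(F_l^\circ(\x))$. If $u_l\neq0$, then $\beta$ kills the image of $d\pi$, for otherwise $G$ has non-zero differential in $u_l$. Thus $\beta$ lies in a space of dimension $j$, and this is also true when $u_l=0$. Finally, $\x$ violates \eqref{e:tame}, by Lemma~\ref{l:spray}.

Suppose first that $\kappa(\x)>J/8$. Consider $F_l^\circ$ as a map on the closed cone $\{\f^\circ=0,\ \kappa>J/8\}$. By Proposition~\ref{p:dim}, its fibre over $0$ has dimension at most $E-d_le-3J/8+O(1)$. The same then holds for every fibre. So the $\x$ with a given value of $j$ have dimension at most $E-j-3J/8+O(1)$.

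Suppose instead that $\df(F_i^\circ(\x))>J/(8k)$ for some $i<l$. Every fibre of the map $(F_i^\circ,F_l^\circ)$ on $\{\f^\circ=0\}$ has dimension at most $E-d_ie-d_le+O(1)$, again by Proposition~\ref{p:dim}. So the $\x$ with a given value of $j$ have dimension at most $E-j-J/(8k)+O(1)$. In both cases, adding $j$ for the choice of $\beta$ gives \eqref{e:Sigma}.

Now let $a_\nu$ be the sum $\sum_\x w(\x)(\Lambda^*-\Lambda_J^{\mathrm{maj}})(F_l(\x))$, formed over $\FF_{q^\nu}$. Let $\tau$ act on $Y\times U$ by shifting every $u_i$. By orthogonality, $q^{\nu r}a_\nu$ is the sum of $\psi(\operatorname{Tr}G)$ over the fixed points of $\tau\circ\mathrm{Fr}_q^\nu$. We have $\dim Y\leq\dim Y_\infty\leq E+r+O(1)$, and the right hand side of \eqref{e:Sigma} may be taken to exceed $r$. The automorphism $\tau$ has finite order, preserves $G$ and commutes with Frobenius. The trace formula, Deligne's bound on weights \cite[Th\'eor\`eme 3.3.1]{Deligne} and Proposition~\ref{p:vanish} therefore give $a_\nu=O(T^\nu)$, where
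$$
T=q^{E-J/(16k)+O(1)} .
$$

On the other hand, insert \eqref{e:major} and \eqref{e:Lambda} into the definition of $a_\nu$. Split the divisors $Z$ according to their multiplicity at $\infty$. Express each divisibility condition with a new variable for the quotient, and each condition on an exact degree with a new variable for the inverse of the leading coefficient. This writes $a_\nu$ as a combination of $O(e^{k+1})$ sums of the type in Lemma~\ref{l:betti}, with $N\leq Ce$. The coefficients are integers of size $O(e^k)$ times powers of $q^\nu$. Hence $(a_\nu)$ has complexity at most $C^e$, and \eqref{e:complexity} gives $|a_1|\leq C^eT$.

Finally, Lemma~\ref{l:weil} and \eqref{e:upper} allow us to replace $\Lambda_J^{\mathrm{maj}}$ by $\Lambda_J^\sharp$, since $3J-e/2\leq-J$.
\end{proof}

\subsection{Removing the equations}

\begin{prop}\label{p:eq}
Let $1\leq J\leq e/20$, and let $D_1,\dots,D_k$ be effective divisors with $\deg M+\sum\deg D_i\leq J/(4R)$. Then
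$$
\Big|\sum_{\substack{\x\in P_e^n,\ \x\equiv\b\bmod M\\ D_i\mid F_i(\x)\ (1\leq i\leq k)}}\Big(\1_{\f(\x)=0}-q^{-R(de+1)}\sum_{\deg Z\leq J}c_Z(\f(\x))\Big)\Big|\leq C^eq^{E-J/8+O(1)} .
$$
\end{prop}

\begin{proof}
Let $\widehat Y$ be the cone of $(z,\x)$ with $\x\equiv z\b\bmod M$ and $D_i\mid\widetilde F_i(z,\x)$ for all $i$. Let $U$ be the set of functionals $\alpha$ on $P_{de}^R$ with $\deg\alpha>J$, and let $G=\alpha(\widetilde\f(z,\x))$. Thus $r=R(de+1)$ and $\dim Y\leq E+r$.

Put $s=\deg M+\sum\deg D_i$, and let $\rho\in P_s$ define the sum of these divisors. Translation of $\x$ by $\rho P_{e-s}^n$ preserves $\widehat Y$. So at a point of $\Sigma$ we have $\f^\circ(\x)=0$, and $\alpha$ kills $\rho\,\nabla\f^\circ(\x)P_{e-s}^n$.

Write $\kappa=\kappa_{\f^\circ}(\x)$. By Lemma~\ref{l:coker}, the functional $\alpha$ lies in a space of dimension at most $Rs+2\kappa$. Moreover $\kappa>J/2$, for otherwise the same lemma would give $\deg\alpha\leq s+\kappa\leq J$. Proposition~\ref{p:dim} now shows that
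$$
\dim\Sigma\leq\max_{\kappa>J/2}\,(E-3\kappa+Rs+2\kappa)+O(1)\leq E-J/4+O(1).
$$
We conclude as in the previous proof, using Proposition~\ref{p:vanish}, Lemma~\ref{l:betti}, \eqref{e:major} and \eqref{e:complexity}.
\end{proof}

\subsection{Deduction of Theorem~\ref{t:main}}
We may assume that $e$ is large. Let
$$
S=\sum_{\substack{\x\in P_e^n,\ \f(\x)=0\\ \x\equiv\b\bmod M}}\Lambda^*(F_1(\x))\cdots\Lambda^*(F_k(\x)).
$$
There are $O(q^{d_ie/2+1})$ constants and proper prime powers in $P_{d_ie}$. By \eqref{e:upper}, the sum $S$ therefore equals $d_1\cdots d_ke^k$ times the number we want, with an error $O(C^eq^{E-e/2})$.

Put $\eta=1/(200(k+n))$ and $J_i=\lfloor\eta^{i+1}e\rfloor$ for $0\leq i\leq k$. Then $\deg M+\sum_{i>l}J_i\leq2\eta J_l$ for every $l$. For $l=k,k-1,\dots,1$ in turn, replace $\Lambda^*(F_l(\x))$ by $\Lambda^\sharp_{J_l}(F_l(\x))$. To estimate the error at step $l$, expand the factors already replaced into divisibility conditions. This costs a factor $O(q^{4\eta J_l})$. By Proposition~\ref{p:peel}, the error is
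$$
\ll C^eq^{E+4\eta J_l-J_l/(16k)}\ll C^eq^{E-J_k/(32k)} .
$$
Next apply Proposition~\ref{p:eq} with $J=J_0$ in the same way, with the same bound for the error. The resulting main term is
$$
q^{-R(de+1)}(1-q^{-1})^k\sum_{\deg Z_i\leq J_i}\ \sum_{\substack{\x\in P_e^n\\ \x\equiv\b\bmod M}}c_{Z_0}(\f(\x))\prod_{i=1}^k\prod_{v\mid Z_i}\ve_v(F_i(\x)),
$$
where $Z_1,\dots,Z_k$ are square-free. The moduli have total degree at most $e$, so $\x$ is equidistributed modulo their product. Hence the inner sum is $q^{n(e+1)}A(Z_0,\dots,Z_k)$. By Lemma~\ref{l:series},
$$
S=q^E\left(\mathfrak S+O(C^eq^{-J_k/(32k)})\right).
$$
The theorem follows with $\delta=\eta^{k+1}/(64k)$, once $q_0$ is large enough that $q_0^{\delta}\geq C$. \qed

\section{Arithmetic deductions}

\begin{proof}[Proof of Theorem~\ref{t:linear}]
Let $g$ be a non-trivial combination of the $f_i$, and complete it to a basis of their span. By Euler's identity, a non-zero common zero of $\nabla g$ and the other $R-1$ basis elements would be a singular point of $X$. So $\{\nabla g=0\}$ has dimension at most $R-1$. Hence each system $(\f,L_i,L_j)$ has rank at least $n-R+1\geq18d(R+2)$. Theorem~\ref{t:main} with $M=1$ now gives the asymptotic formula and $\mathfrak S>0$.

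For the density, recall that $X$ is geometrically irreducible and lies in no hyperplane. By the Lang--Weil estimate, for large $q$ the affine cone over $X$ has a smooth $\FF_q$-point at which no $L_i$ vanishes. Its lifts to $\FF_q[[t]]$ are Zariski dense in the cone. Given a proper closed subset, choose a lift outside it, and then a power $M$ of $t$ such that the class of this lift modulo $M$ avoids the subset. For this class, the local density at $t$ is positive by Hensel's lemma. Theorem~\ref{t:main} then provides a prime point in the class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lines}]
The coefficients of the powers of $s$ in $\f(\x+s\y)$ are $(d+1)R$ forms of degree $d$ in $2n$ variables. A non-trivial combination of them is given by a functional $\beta\neq0$ on $P_d^R$, where the polynomial variable is now $s$. Its gradients in $\x$ and $\y$ are $\beta\circ\nabla\f(\x+s\y)$ and $\beta\circ s\nabla\f(\x+s\y)$. Since $P_d=P_{d-1}+sP_{d-1}$, Lemma~\ref{l:bad}(1) shows that this system has rank at least
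$$
n-R+1\geq18d\big((d+1)R+2\big).
$$
We apply Theorem~\ref{t:main} to it, with the $mn$ pairwise non-proportional linear forms $x_i+c_jy_i$. If two of these forms take proportional values, then one further linear form vanishes. By Proposition~\ref{p:dim} and \eqref{e:count}, such solutions make up a proportion $O(C^eq^{-e})$ of the total. For the remaining solutions, $\x$ and $\y$ are linearly independent over $\FF_q(t)$, and so they span a line in $X$.
\end{proof}

\end{document}
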